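\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{rk}[defn]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Li}{\mathscr{L}}
\newcommand{\lam}{\lambda_{\operatorname{ALE}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\numberwithin{equation}{section}

\begin{document}
\title[A stability criterion for Ricci-flat ALE metrics]{A complete criterion for the dynamical stability of Ricci-flat ALE metrics}
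\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Ricci-flat ALE metric of dimension $n\geq4$ is dynamically stable along the Ricci flow if and only if it is a local maximum of the functional $\lam$ of Deruelle and Ozuch. Otherwise, an ancient Ricci flow comes out of it. Neither integrability nor an $L^2$-\L{}ojasiewicz inequality is assumed. The perturbations may decay like $r^{-\tau}$ for any $\tau>0$, or be small in $L^p\cap L^\infty$ for any finite $p$. Earlier results required $\tau>1$ or $p<n$, even for the Eguchi-Hanson metric. The stability theorem is false for $\tau=0$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Ricci-flat asymptotically locally Euclidean (ALE) manifolds are basic non-compact fixed points of the Ricci flow, and they are the bubbles that form when Einstein $4$-manifolds degenerate without collapsing. On a closed manifold, Haslhofer and M\"uller \cite{HM} showed that a Ricci-flat metric is dynamically stable exactly when it locally maximizes Perelman's $\lambda$-functional, and that otherwise it is the backward limit of a nontrivial ancient flow. The purpose of this article is to prove the same alternative for every Ricci-flat ALE manifold $(N^n,g_b)$, $n\geq4$.

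\subsection*{The functional $\lam$ and its \L{}ojasiewicz inequality}
Let $\rho$ be the radius function of $N$, and let $C^{2,\alpha}_\tau$ be the weighted H\"older space of tensors decaying like $\rho^{-\tau}$. For $\beta\in(\frac{n-2}2,n-2)$ and $\alpha\in(0,1)$, Deruelle and Ozuch \cite{DO1} defined a version $\lam$ of Perelman's functional on a $C^{2,\alpha}_\beta$-neighborhood of $g_b$. They proved that, for some $\theta\in(0,1]$,
\begin{equation}\label{loj}
|\lam(g)|^{2-\theta}\leq C\|\rho\,\nabla\lam(g)\|_{L^2}^2,
\end{equation}
and that $\theta=1$ if $g_b$ is integrable. We call $g_b$ \emph{stable} if it is a local maximum of $\lam$ for one such pair $(\beta,\alpha)$. Integrable, linearly stable metrics are stable \cite{DO1}, and these include all Calabi-Yau ALE metrics \cite{DK}.

The Ricci flow only dissipates the unweighted norm $\|\nabla\lam\|^2_{L^2}$. For this reason the stability and instability theorems of \cite{DO2} \emph{assume} that \eqref{loj} holds without the factor $\rho$. They concern perturbations of order $\tau>\frac{n-2}2$, and their hypothesis is verified there when $g_b$ is integrable, $n\geq5$ and $\tau>\frac n2$.

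\subsection*{The stability criterion}
Our main result removes this hypothesis and allows any positive decay rate. Set
\[
\kappa(\tau):=\min\Big\{\frac\tau2,\frac{\theta}{2(1-\theta)}\Big\},
\]
with $\theta$ as in \eqref{loj}. In the integrable case $\kappa(\tau)=\frac\tau2$.

\begin{theo}[Stability]\label{thm-A}
Let $(N^n,g_b)$, $n\geq4$, be a stable Ricci-flat ALE manifold. Let $\tau\in(0,n-2)$, $\alpha\in(0,1)$ and $0<\kappa<\kappa(\tau)$. For every $\eps>0$ there is $\delta>0$ such that the Ricci flow $\bar g(t)$ starting at any smooth metric of $B_{C^{2,\alpha}_\tau}(g_b,\delta)$ is immortal, stays in $B_{C^{2,\alpha}_\tau}(g_b,\eps)$, and converges to a Ricci-flat ALE metric $\bar g_\infty$ with
\[
\|\bar g(t)-\bar g_\infty\|_{C^0}\leq Ct^{-\kappa},\qquad t\geq1.
\]
The convergence also holds, at a polynomial rate, in $C^{2,\alpha'}_{\tau'}$ for all $\tau'\in(0,\tau)$ and $\alpha'\in(0,\alpha)$.
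\end{theo}

No diffeomorphism is needed in this statement. For the Ricci-DeTurck flow one can dispense with derivatives and with pointwise decay. Define
\[
\|h\|_{\mathcal M_\tau}:=\|h\|_{C^0}+\sup_{x\in N,\ r\geq1}r^{\tau-n}\int_{B(x,r)}|h| .
\]
The space $\mathcal M_\tau$ contains $C^0_\tau$, and it contains $L^p\cap C^0$ if $\tau\leq n/p$.

\begin{theo}[Rough perturbations]\label{thm-B}
Let $g_b$, $\tau$ and $\kappa$ be as in Theorem \ref{thm-A}. For every $\eps>0$ there is $\delta>0$ with the following property. If $g_0$ is a continuous metric with $\|g_0-g_b\|_{\mathcal M_\tau}<\delta$, then the Ricci-DeTurck flow $g(t)$ with background $g_b$ starting at $g_0$ is immortal, satisfies $\|g(t)-g_b\|_{C^0}<\eps$, and converges in every $C^k$ norm to a Ricci-flat ALE metric $g_\infty$. Moreover,
\[
\|g(t)-g_\infty\|_{C^0}+\int_t^\infty\|\Ric(g(s))\|_{C^0}\,ds\leq Ct^{-\kappa},\qquad t\geq1 .
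\]
In particular, small perturbations in $L^p\cap C^0$ converge for every $p\in[1,\infty)$. If $p>\frac n{n-2}$, they also remain small in $L^p$.
\end{theo}

\begin{theo}[Instability]\label{thm-C}
Let $(N^n,g_b)$, $n\geq4$, be a Ricci-flat ALE manifold which is not a local maximum of $\lam$ in $C^{2,\alpha}_\tau$, where $\tau\in(\frac{n-2}2,n-2)$ and $\alpha\in(0,1)$. Let $0<\kappa<\kappa(\tau)$. Then there is an ancient Ricci flow $(\bar g(t))_{t\leq0}$, which is not Ricci-flat, such that $\|\bar g(t)-g_b\|_{C^{2,\alpha}_\tau}=O(|t|^{-\kappa})$ as $t\to-\infty$.
\end{theo}

\begin{coro}\label{coro}
Let $(N^n,g_b)$, $n\geq 4$, be Ricci-flat ALE, and let $\tau\in(0,n-2)$ and $\alpha\in(0,1)$. The following are equivalent:
\begin{enumerate}
\item $g_b$ is a local maximum of $\lam$;
\item the conclusion of Theorem \ref{thm-A} holds in $C^{2,\alpha}_\tau$;
\item every ancient Ricci flow converging to $g_b$ in $C^{2,\alpha}_\tau$ as $t\to-\infty$ is constant.
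\end{enumerate}
\end{coro}

Proposition \ref{prop-sharp} shows that, for every $g_b$, the conclusion of Theorem \ref{thm-A} fails when $\tau=0$ and when $\kappa>\frac\tau2$. So the condition $\tau>0$ is optimal, and in the integrable case the rate is optimal up to its endpoint. For comparison, \cite{DO2} gives the exponents below $\frac\tau2-\frac n4$ in that case.

The other stability results for non-flat ALE metrics assume integrability. Deruelle and Kr\"oncke \cite{DK} treated perturbations in $L^2\cap L^\infty$. Kr\"oncke and Petersen \cite{KP2} reached $L^p\cap L^\infty$ with $p<n$ when there is a parallel spinor. The closest work is that of Stolarski and Waldron \cite{SW}. For integrable, linearly stable metrics whose infinitesimal deformations decay like $\rho^{-n}$, they prove the stability of the Ricci-DeTurck flow in $C^{2,\alpha}_\tau$ for $1<\tau<n-2$ and in $L^p\cap L^\infty$ for $1<p<n$. To our knowledge, no Ricci-flat ALE metric has been shown to be non-integrable or unstable. However, the ranges $\tau\leq1$ and $p\geq n$ are new even for the Eguchi-Hanson metric.

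\subsection*{A reduced energy}
There are two difficulties. First, $\lam$ is not defined along the flow when $\tau\leq\frac{n-2}2$. Second, the perturbation is expected to have size $t^{-\tau/2}$, so the quadratic errors are not integrable in time when $\tau\leq1$. This is the obstacle to $p\geq n$ pointed out in \cite{KP2}.

We use the fact that, on the region $\rho\ll\sqrt t$, the slowly decaying part of the perturbation is nearly an affine tensor field, and affine fields are pure gauge. We therefore perform a Lyapunov-Schmidt reduction, in the spirit of \cite{LSim}, on the space of all solutions of the linearized equation with less than quadratic growth. This attaches to each metric a rapidly decaying model, and $\lam$ of the model is an almost monotone energy. Inequality \eqref{loj} is applied only to these models, for which the weight $\rho$ is harmless. The far field then acts as a forcing term of size about $t^{-1-\tau/2}$, which is integrable for every $\tau>0$.

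As in \cite{SW}, we estimate the velocity of the flow rather than the metric, and \eqref{almost-orth} below is a non-integrable counterpart of their almost-orthogonality property. The use of a \L{}ojasiewicz inequality in the presence of a decaying forcing term goes back at least to \cite{HT,CJ}. The ancient flow is obtained by the limiting scheme of \cite{HM,DO2}.

\subsection*{Outline of paper}
Section \ref{sec-1} fixes notation and lists the results that we quote. Section \ref{sec-2} contains the parabolic estimates and Section \ref{sec-3} constructs the reduced energy. Theorems \ref{thm-A} and \ref{thm-B} are proved in Section \ref{sec-4}. Theorem \ref{thm-C} and Corollary \ref{coro} are proved in Section \ref{sec-5}.

\section{Ricci-flat ALE metrics and the functional $\lam$}\label{sec-1}

\subsection{Notation and function spaces}
By \cite{BKN}, the complement of a compact subset of $N$ has coordinates $x$ in $\RR^n/\Gamma$ in which $g_b-g_e=O(|x|^{1-n})$, with the corresponding decay of all derivatives. Here $\Gamma\subset SO(n)$ acts freely on the sphere. If $\Gamma$ is trivial, then $(N,g_b)$ is Euclidean by the Bishop-Gromov theorem. Otherwise,
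\begin{equation}\label{novector}
\text{$\Gamma$ fixes no nonzero vector of $\RR^n$.}
\end{equation}

Let $\rho\geq1$ be smooth and equal to $|x|$ near infinity, and let $B_R:=\{\rho\leq R\}$. Let $\chi_\infty$ be a cut-off function supported in the chart and equal to $1$ near infinity. Unless another metric is indicated, norms, $\nabla$, $\Delta$, $\Rm$ and the $L^2$ product $\langle\cdot,\cdot\rangle$ refer to $g_b$. For any real $\beta$, set
\[
\|u\|_{C^{k,\alpha}_\beta}:=\sup_N\rho^\beta\Big(\sum_{i\leq k}\rho^i|\nabla^iu|+\rho^{k+\alpha}[\nabla^ku]_\alpha\Big),
\]
where the seminorm at $x$ is taken on $B(x,c\rho(x))$ for a small fixed $c$. The spaces $C^k_\beta$ are defined in the same way. Ricci flows are complete with bounded curvature on compact time intervals, so they are determined by their initial data \cite{CZ}.

Let $L:=\Delta+2\Rm$ be the Lichnerowicz operator. We use the standard weighted theory for $L$ and for $\Delta$ on tensors \cite{LM,Bar,Mar}. If $\beta\notin\mathbb Z$, each of these operators is Fredholm from $C^{k+2,\alpha}_\beta$ to $C^{k,\alpha}_{\beta+2}$, and its range is the annihilator of its kernel in $C^0_{n-2-\beta}$. An element of the kernel in $C^0_\beta$ is, near infinity, a sum of homogeneous harmonic $\Gamma$-invariant tensors and an error in $C^k_{\beta'}$, for any $\beta'<\beta+n-1$. Finally, a solution of $\Delta u=0$ which tends to $0$ at infinity vanishes, by the maximum principle.

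\subsection{Main properties of $\lam$}
The following statement contains everything we need about $\lam$.

\begin{theo}[\cite{DO1}, see also {\cite[Section 1]{DO2}}]\label{thm-DO}
Let $\beta\in(\frac{n-2}2,n-2)$ and $\alpha\in(0,1)$. On a $C^{2,\alpha}_\beta$-neighborhood of $g_b$, the functional $\lam$ is analytic, it is nondecreasing along the Ricci flow, and
\begin{equation}\label{firstvar}
d_g\lam(k)=\int_N\langle\nabla\lam(g),k\rangle_g\,e^{-f_g}d\mu_g,\qquad \nabla\lam(g):=-\Ric(g)-\nabla^{g,2}f_g .
\end{equation}
Here $w=e^{-f_g/2}$ is the solution of $-4\Delta_gw+\R_gw=0$ with $w-1\in C^{2,\alpha}_\beta$. Inequality \eqref{loj} holds on this neighborhood. The second variation at $g_b$ in a divergence-free direction $k$ is $\frac12\langle Lk,k\rangle$.
\end{theo}

By \eqref{loj}, $\lam$ vanishes at the Ricci-flat metrics of this neighborhood. Since $\Delta:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta+2}$ is invertible, the equation for $w$ gives
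\begin{equation}\label{f-est}
\|f_g\|_{C^{2,\alpha}_\beta}\leq C\|\R_g\|_{C^{0,\alpha}_{\beta+2}} .
\end{equation}
From now on we fix one such pair $(\beta,\alpha_0)$ and its exponent $\theta$. If $g_b$ is stable, we choose a pair for which it is a local maximum. Increasing $\beta$ slightly preserves both this property and \eqref{loj}, so we assume $\beta\notin\mathbb Z$. Note that $\beta>1$ and $2\beta+2>n$.

\subsection{The Lichnerowicz operator}
Let $K$ be the finite-dimensional space of solutions of $Le=0$ that tend to $0$ at infinity. Let $K^+$ be the span of the $L^2$ eigentensors of $L$ with positive eigenvalue. Results like the next lemma appear in \cite{DK,KP1,DO1}. We include a proof because we assume no linear stability.

\begin{lemma}\label{lem-L}
\begin{enumerate}
\item The elements of $K$ are trace-free, divergence-free, and lie in $C^k_n$ for all $k$.
\item $K^+$ is finite-dimensional and its elements decay exponentially. If $g_b$ is stable, then $K^+=0$.
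\item Let $\Pi$ and $\Pi^+$ be the $L^2$ projections onto $K$ and $K^+$, and let $\Pi^-:=1-\Pi-\Pi^+$. Then
\begin{equation}\label{localdecay}
\|\rho^{-1}e^{tL}\Pi^-u\|_{L^2}\leq C(1+t)^{-1}\|\rho u\|_{L^2}.
\end{equation}
\end{enumerate}
\end{lemma}

By (1) and (2), $\Pi$ and $\Pi^+$ extend to bounded maps on $C^0_\gamma$ for every $\gamma>0$.

\begin{proof}
(1) In the Euclidean case $K=0$, so assume \eqref{novector}. If $e\in K$, then $\tr e$ and $\dv e$ are harmonic and decay, so they vanish. Since $n\geq4$, we can expand
\[
e_{ij}=a_{ij}|x|^{2-n}+b_{ijk}x^k|x|^{-n}+O(|x|^{-n}),
\]
and both leading terms have zero Euclidean divergence. This gives $a=0$ and $n\,b_{ijk}x^ix^k=b_{iji}|x|^2$. The vector $b_{iji}$ is $\Gamma$-invariant, hence zero. Thus $b$ is skew in $i,k$ and symmetric in $i,j$, which forces $b=0$.

(2) Let $\dot H^1$ be the completion of $C^\infty_c$ for the norm $\|\nabla u\|_{L^2}$. Hardy's inequality $\|u/\rho\|_{L^2}\leq C\|\nabla u\|_{L^2}$ and the decay of $\Rm$ show that $Q(u):=\|\nabla u\|^2_{L^2}-2\langle\Rm u,u\rangle$ is a compact perturbation of the squared norm of $\dot H^1$. It is negative definite on $K^+$, so $\dim K^+<\infty$. If $Le=\mu e$ with $\mu>0$, then $\Delta|e|\geq\frac\mu2|e|$ near infinity, so $e$ decays exponentially. Also $\Delta\dv e=\mu\dv e$, so $\dv e=0$. The second variation of $\lam$ along $e\neq0$ is then positive, and $g_b$ is not stable.

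(3) The essential spectrum of $L$ lies in $(-\infty,0]$. By density, $Q\geq0$ on the closed subspace $V\subset\dot H^1$ of tensors $L^2$-orthogonal to $K\oplus K^+$. If $u\in V$ and $Q(u)=0$, then $u$ is $Q$-orthogonal to $V$ and to $K\oplus K^+$. Hence $Lu=0$ and $u\in K\cap V=0$. By compactness, $Q(u)\geq c\|\nabla u\|_{L^2}^2\geq c'\|u/\rho\|^2_{L^2}$ on $V$. The spectral theorem now gives $\|\rho^{-1}e^{tL/2}\Pi^-\|_{L^2\to L^2}\leq C(1+t)^{-1/2}$. Composing this operator with its adjoint proves \eqref{localdecay}.
\end{proof}

\subsection{The Ricci-DeTurck flow}
For $g=g_b+h$, let $\cC(g):=\nabla^g-\nabla$ and $W(g):=g^{ij}\cC(g)_{ij}$. The Ricci-DeTurck flow is $\partial_th=\Phi(h)$, where
\begin{equation}\label{Phi}
\Phi(h):=-2\Ric(g)+\Li_{W(g)}g=g^{ij}\nabla^2_{ij}h+2\Rm h+\Rm\ast h\ast h+\nabla h\ast\nabla h .
\end{equation}
The contractions $\ast$ have coefficients depending smoothly on $h$. If $\partial_t\psi_t=-W(g(t))\circ\psi_t$ and $\psi_0=\mathrm{id}$, then $\bar g(t):=\psi_t^*g(t)$ is the \emph{associated Ricci flow}. Differentiating the definition of $W$ gives, for any vector field $X$,
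\begin{equation}\label{DW}
DW_g(\Li_Xg)=\Delta_gX+\Ric(g)X-(\Li_Xg)^{ij}\cC(g)_{ij}.
\end{equation}
We measure the speed of a solution by
\[
\cD(t):=\|\partial_th\|_{C^0}+\|\Ric(g(t))\|_{C^0}+\|\rho^{-1}W(g(t))\|_{C^0}.
\]

We use the standard local theory of $C^0$-small solutions \cite{Shi,MSim,KL,Bam}.
\begin{enumerate}
\item[(a)] A small continuous $h_0$ generates a solution, smooth for $t>0$, which continues as long as it is $C^0$-small. It satisfies $\|h(t)\|_{C^0}\leq e^{Ct}\|h_0\|_{C^0}$.
\item[(b)] If $r\leq c\rho(x)$ and $r^2\leq t$, then $r^{j+2i}|\nabla^j\partial_t^ih|(x,t)\leq C_{ij}\sup_{B(x,r)\times[t-r^2,t]}|h|$. On $\RR^n$ the condition $r\leq c\rho(x)$ is not needed.
\item[(c)] If $\omega:=\|h_0\|_{C^{2,\alpha}_\tau}+\sup_t\|h(t)\|_{C^0_\tau}$ is small, then $\|h(t)\|_{C^{2,\alpha}_\tau}\leq C\omega$, and
\[
\rho^{\tau+2+j}|\nabla^{2+j}h|\leq C_j\,\omega\min\{1,t/\rho^2\}^{\frac{\alpha-j}2},\qquad j\geq1.
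\]
\end{enumerate}
Statements (b) and (c) are the local Schauder estimates, in the interior and up to the initial time. They are applied on the balls $B(x,c\rho(x))$, which have uniformly bounded geometry after rescaling.

\section{Preliminary parabolic estimates}\label{sec-2}

\subsection{Decay of the metric}
Away from the core of $N$, a small solution is governed by its initial data.

\begin{lemma}[A priori decay]\label{lem-ext}
Let $0<\tau'<\tau<n-2$. Let $h$ be a Ricci-DeTurck flow on $[0,T]$ such that $\mu:=\sup_{[0,T]}\|h\|_{C^0}$ is small enough. Then, with constants independent of $T$,
\begin{align}
|h|&\leq C\|h_0\|_{\mathcal M_\tau}(1+t)^{-\tau'/2}+C\mu\rho^{-\tau},\label{ext1}\\
|h|&\leq C\|h_0\|_{C^0_\tau}(\rho^2+t)^{-\tau/2}+C\mu\rho^{-\tau},\label{ext2}
\end{align}
and $\|h(t)\|_{L^{n/\tau}}\leq C\|h_0\|_{L^{n/\tau}}+C\mu$. On $\RR^n$ the terms containing $\mu$ can be omitted.
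\end{lemma}

\begin{proof}
Fix $s\in(1,2)$ with $s\tau<n-2$ and $s\tau'\leq\tau$. By \eqref{Phi},
\[
|\partial_th-\nabla_i(g^{ij}\nabla_jh)|\leq C|\Rm||h|+C|\nabla h|^2 .
\]
The Hessian of $h\mapsto|h|^s$ is at least $s(s-1)|h|^{s-2}$. If $\mu\ll s-1$, it absorbs the gradient term, and we get, in the weak sense,
\[
(\partial_t-\nabla_ig^{ij}\nabla_j)|h|^s\leq C\mu^s|\Rm| .
\]
This operator is uniformly parabolic and in divergence form for the fixed metric $g_b$, which is Ricci-flat with Euclidean volume growth. Its fundamental solution therefore satisfies a Gaussian upper bound for all times \cite{Aro,SC,Stu}. By Duhamel's formula,
\[
|h|^s(x,t)\leq C\int_Nt^{-\frac n2}e^{-\frac{d(x,y)^2}{Ct}}|h_0|^s(y)\,dy+C\mu^s\int_Nd(x,y)^{2-n}|\Rm|(y)\,dy .
\]
Since $|\Rm|\leq C\rho^{-n-1}$, the last integral is at most $C\rho(x)^{2-n}$. Summing over dyadic annuli, the first integral is bounded by $C\|h_0\|^s_{\mathcal M_\tau}(1+t)^{-\tau/2}$, and also by $C\|h_0\|^s_{C^0_\tau}(\rho^2+t)^{-s\tau/2}$. This gives \eqref{ext1} and \eqref{ext2}. For the last estimate, take the $L^{n/(s\tau)}$ norm, which is finite for $\rho^{2-n}$.
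\end{proof}

\subsection{A comparison principle}
Since $\Delta\rho^2-2n=O(\rho^{1-n})$, we can correct $\rho^2$ by a decaying function to make its Laplacian constant. Adding a large constant, we obtain for any given $D_0>4$ a function $\sigma$ such that
\begin{equation}\label{sigma}
C^{-1}\rho^2\leq\sigma\leq C\rho^2,\qquad\Delta\sigma=2n,\qquad|\nabla\sigma|^2\leq D_0\sigma,\qquad|\nabla^k\sigma|\leq C_k\rho^{2-k}.
\end{equation}
In the rest of this section, $\cR$ denotes an operator of the form
\[
\cR u=\mathbf a^{ij}\nabla^2_{ij}u+\mathbf b\ast\nabla u+\mathbf c\ast u
\]
with time-dependent coefficients.

\begin{lemma}[Weighted comparison]\label{lem-comp}
Let $0<\ell<n$. There are $\eps_0,C>0$ with the following property. Let $u$ be a bounded tensor solving $\partial_tu=\Delta u+\cR u+f$ on $N\times[0,T]$, and assume
\[
|\mathbf a|+\rho|\mathbf b|\leq\eps_0,\quad|\mathbf b|^2+|\mathbf c|\leq\mu\rho^{-\ell},\quad|u(0)|\leq\Lambda\rho^{-\ell},\quad|f|\leq\Lambda(\rho^2+t)^{-1-\frac\ell2}.
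\]
Then
\[
|u|\leq C\Lambda(\rho^2+t)^{-\frac\ell2}+C\mu\int_0^t(\rho^2+t-s)^{-\frac\ell2}\|u(s)\|_{C^0}\,ds .
\]
\end{lemma}

\begin{proof}
For a function $\phi$, set $H\phi:=\partial_t\phi-\Delta\phi-\mathbf a^{ij}\nabla^2_{ij}\phi-\eps_0\rho^{-1}|\nabla\phi|$. This operator is superadditive. Where $u\neq0$, write $u=|u|\hat u$. The second order terms of the equation produce a good term at least as large as $\frac12|u||\nabla\hat u|^2$, and $|\nabla u|\leq|\nabla|u||+|u||\nabla\hat u|$. Hence
\[
H|u|\leq(|\mathbf b|^2+|\mathbf c|)|u|+|f|\leq\mu\rho^{-\ell}\|u(t)\|_{C^0}+|f| .
\]

Choose $\ell<n'<n$ and $4<D_0<D<4n/n'$, and let $G:=t^{-n'/2}e^{-\sigma/(Dt)}$. By \eqref{sigma}, for every value of $\mathbf a$ with $|\mathbf a|\leq\eps_0$,
\[
HG\geq\frac Gt\Big(\frac{2n-C\eps_0}D-\frac{n'}2\Big)+\frac{G\sigma}{Dt^2}\Big(1-\frac{(1+\eps_0)D_0}D\Big)\geq c\,\frac Gt
\]
if $\eps_0$ is small. Set $\Psi(x,t):=\int_0^\infty G(x,t+s)\,s^{\frac{n'-\ell}2-1}ds$. We have $G\leq C(\sigma+t)^{-n'/2}$, and the range $\sigma+t\leq s\leq2(\sigma+t)$ gives matching lower bounds. Therefore $\Psi$ is comparable to $(\rho^2+t)^{-\ell/2}$, and $H\Psi\geq c(\rho^2+t)^{-1-\ell/2}$. It follows that
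\[
\bar\Psi:=C\Lambda\Psi(\cdot,t)+C\mu\int_0^t\Psi(\cdot,t-s)\|u(s)\|_{C^0}\,ds
\]
satisfies $H\bar\Psi\geq\mu\rho^{-\ell}\|u(t)\|_{C^0}+|f|$ and $\bar\Psi(0)\geq|u(0)|$. The function $\sigma+Ct$ is a proper strict supersolution. By the maximum principle, $|u|\leq\bar\Psi+\eta(\sigma+Ct)$ for every $\eta>0$.
\end{proof}

\subsection{Local decay transverse to the kernel}

\begin{lemma}\label{lem-loc}
Let $\gamma\in(0,1)$, $R\geq1$ and $\eta>0$. There are $S\geq1$ and $\eps_1>0$ with the following property. If $v$ is a compactly supported solution of $\partial_tv=Lv+\cR v+f$ on $N\times[0,S]$, and $|\mathbf a|+|\mathbf b|+|\mathbf c|\leq\eps_1$, then
\[
\|\Pi^-v(S)\|_{C^0(B_R)}\leq\eta\|v(0)\|_{C^0_\gamma}+\eps_1^{-1}\sup_{[0,S]}\|f\|_{C^0_\gamma}.
\]
\end{lemma}

\begin{proof}
First consider $v=e^{tL}v_0$ with $\|v_0\|_{C^0_\gamma}\leq1$. Write
\[
v=v_1+v_2,\qquad v_1:=e^{t\Delta}v_0,\qquad v_2=2\int_0^te^{(t-s)L}\Rm v_1(s)\,ds .
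\]
By Lemma \ref{lem-comp}, $|v_1|\leq C(\rho^2+t)^{-\gamma/2}$. Lemma \ref{lem-L} and dominated convergence show that $\|\Pi^-v_1(t)\|_{C^0}\to0$, uniformly in $v_0$. Moreover $\|\rho\Rm v_1(s)\|_{L^2}\leq C(1+s)^{-\gamma/2}$, so \eqref{localdecay} gives
\[
\|\rho^{-1}\Pi^-v_2(t)\|_{L^2}\leq C\int_0^t(1+t-s)^{-1}(1+s)^{-\gamma/2}ds\longrightarrow0 .
\]
Since $\Pi^-v$ also solves the equation $\partial_t=L$, interior estimates yield
\begin{equation}\label{frozen}
\|\Pi^-e^{tL}\|_{C^0_\gamma\to C^0(B_R)}\longrightarrow0\qquad\text{as }t\to\infty .
\end{equation}

For the general equation, the maximum principle applied to $\rho^{2\gamma}|v|^2$ gives
\begin{equation}\label{growth}
\|v(t)\|_{C^0_\gamma}\leq e^{C_0t}\big(\|v(0)\|_{C^0_\gamma}+\sup\|f\|_{C^0_\gamma}\big).
\end{equation}
Choose $S$ so that the norm in \eqref{frozen} is less than $\eta e^{-C_0}$ at time $S-1$. Suppose that no $\eps_1$ works. After normalization we get solutions $v_i$ such that the coefficients of $\cR_i$ tend to $0$ and
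\[
\|v_i(0)\|_{C^0_\gamma}\leq1,\qquad\sup\|f_i\|_{C^0_\gamma}\to0,\qquad\|\Pi^-v_i(S)\|_{C^0(B_R)}\geq\eta .
\]
By \eqref{growth} and interior $W^{2,p}$ estimates, a subsequence converges locally uniformly on $N\times(0,S]$ to a solution of $\partial_tv=Lv$ with $\|v(t)\|_{C^0_\gamma}\leq e^{C_0t}$. The projections converge by dominated convergence. Hence $\|\Pi^-e^{(S-1)L}v(1)\|_{C^0(B_R)}\geq\eta$, contrary to the choice of $S$.
\end{proof}

\section{The reduced energy}\label{sec-3}

Throughout this section $g_b$ is not Euclidean, so \eqref{novector} holds.

\subsection{Model metrics}
Let $\mathcal A$ be the space of $\Gamma$-invariant constant symmetric $2$-tensors on $\RR^n$, and let $\mathcal X:=\chi_\infty\mathcal A\oplus C^{6,1/2}_\beta$. By \eqref{Phi}, $\Phi$ is a smooth map from a neighborhood of $0\in\mathcal X$ to $C^{4,1/2}_{\beta+2}$. Green's formula and Lemma \ref{lem-L}(1) show that
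\begin{equation}\label{green}
\Pi Lk=0\qquad\text{for all }k\in C^2_{\gamma-2},\ \gamma>0 .
\end{equation}
The range of $L$ on $C^{6,1/2}_\beta$ is $K^\perp$, so it contains $L(\chi_\infty A)$ for each $A\in\mathcal A$. Therefore the finite-dimensional space $K_0:=\ker L\cap\mathcal X$ contains $K$, and every $A\in\mathcal A$ is the limit at infinity of an element of $K_0$. We write $A_\xi$ for the limit of $\xi\in K_0$.

By the implicit function theorem, each small $\xi\in K_0$ determines a unique small tensor $h_\xi\in\xi+(C^{6,1/2}_\beta\cap K^\perp)$ such that
\[
\zeta_\xi:=\Phi(h_\xi)\in K .
\]
The map $\xi\mapsto h_\xi$ is smooth and $h_\xi=\xi+O(|\xi|^2)$. Set $g_\xi:=g_b+h_\xi$ and $W_\xi:=W(g_\xi)$.

\begin{lemma}[Energy of the models]\label{lem-F}
For small $\xi$,
\begin{equation}\label{model-ric}
\|W_\xi\|_{C^5_{\beta+1}}+\|2\Ric(g_\xi)+\zeta_\xi\|_{C^4_{\beta+2}}\leq C|\xi||\zeta_\xi| .
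\end{equation}
There is a $C^1$ function $F$ near $0\in K_0$, nonpositive if $g_b$ is stable, such that for all $e\in K$,
\begin{equation}\label{F-est}
|F(\xi)|^{2-\theta}\leq C|\zeta_\xi|^2,\qquad|dF_\xi|\leq C|\zeta_\xi|,\qquad\big|dF_\xi(e)-\tfrac12\langle\zeta_\xi,e\rangle\big|\leq C|\xi||\zeta_\xi||e| .
\end{equation}
\end{lemma}

\begin{proof}
Apply the Bianchi operator $\dv_{g_\xi}-\frac12\nabla\tr_{g_\xi}$ to the identity $\zeta_\xi=-2\Ric(g_\xi)+\Li_{W_\xi}g_\xi$. Since $\zeta_\xi$ is trace-free and divergence-free for $g_b$, we obtain
\[
\|\Delta_{g_\xi}W_\xi+\Ric(g_\xi)W_\xi\|_{C^{3,1/2}_{\beta+3}}\leq C|\xi||\zeta_\xi| .
\]
The operator on the left is a small perturbation of $\Delta:C^{5,1/2}_{\beta+1}\to C^{3,1/2}_{\beta+3}$, which is injective with closed range. This proves \eqref{model-ric}.

For small $A\in\mathcal A$, the formula $\phi_A(x):=x+\chi_\infty(x)\big((1+A)^{-1/2}x-x\big)$ defines a diffeomorphism of $N$ which pulls $g_e+A$ back to $g_e$ near infinity. Set $\hat g_\xi:=\phi_{A_\xi}^*g_\xi$. Each derivative in $A$ costs one weighted derivative in space, so $\xi\mapsto\hat g_\xi-g_b$ is a $C^2$ map into $C^3_\beta$. Its differential at $0$ is the identity on $K$. Define
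\[
F(\xi):=\lam(\hat g_\xi).
\]
By \eqref{model-ric}, $\Ric(\hat g_\xi)=-\frac12\zeta_\xi+O(|\xi||\zeta_\xi|)$ in $C^1_{\beta+2}$. As $\tr\zeta_\xi=0$, the scalar curvature of $\hat g_\xi$ is $O(|\xi||\zeta_\xi|)$ in this space. By \eqref{f-est},
\[
\|\nabla\lam(\hat g_\xi)-\tfrac12\zeta_\xi\|_{C^0_{\beta+2}}\leq C|\xi||\zeta_\xi| .
\]
Since $\rho^{-2\beta-2}$ is integrable, \eqref{F-est} follows from \eqref{loj} and \eqref{firstvar}.
\end{proof}

\subsection{Gauge modes with linear growth}
Let $\mathcal Y$ be the space of $\Gamma$-equivariant homogeneous quadratic vector fields on $\RR^n$. The map $Y\mapsto\Li_Yg_e$ from quadratic vector fields to symmetric $2$-tensors with linear coefficients is injective, because Killing fields are affine. It is bijective by a count of dimensions. So it identifies $\mathcal Y$ with the $\Gamma$-invariant such tensors.

\begin{lemma}\label{lem-J}
There are tensors $J_\xi Y\in C^3_{-1}$, linear in $Y\in\mathcal Y$ and smooth in $\xi$, such that $|J_\xi Y-\Li_Y(g_e+A_\xi)|\leq C|Y|$ near infinity and
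\begin{equation}\label{J-est}
DW_{g_\xi}(J_\xi Y)=0,\qquad\|D\Phi_{h_\xi}(J_\xi Y)\|_{C^1_1}\leq C|Y||\zeta_\xi| .
\end{equation}
For $\gamma\in(0,1)$, the kernel of $L$ in $C^{2,\gamma}_{\gamma-2}$ is $K_1:=K_0\oplus J_0\mathcal Y$.
\end{lemma}

\begin{proof}
Let $\mathcal P_\xi X:=DW_{g_\xi}(\Li_Xg_\xi)$, as in \eqref{DW}. The Laplacian of $Y$ for the flat metric $g_e+A_\xi$ is a $\Gamma$-invariant constant vector, so it is zero by \eqref{novector}. Hence $\mathcal P_\xi(\chi_\infty Y)\in C^{3,1/2}_\beta$.

Since $\beta>1$, we can choose $\beta'\in(-1,0)$ with $\beta'+2\leq\beta$. On vector fields, $\Delta:C^{5,1/2}_{\beta'}\to C^{3,1/2}_{\beta'+2}$ is surjective. It is also injective, since an element of its kernel tends to an invariant constant vector, that is, to $0$. So $\mathcal P_\xi$ is invertible between these spaces for small $\xi$. Let $X\in\chi_\infty Y+C^{5,1/2}_{\beta'}$ be the solution of $\mathcal P_\xi X=0$, and set $J_\xi Y:=\Li_Xg_\xi$. This tensor has the stated asymptotics. By naturality of the Ricci tensor,
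\[
D\Phi_{h_\xi}(J_\xi Y)=-2\Li_X\Ric(g_\xi)+\Li_{W_\xi}(J_\xi Y),
\]
and \eqref{J-est} follows from \eqref{model-ric}. In particular $LJ_0Y=0$.

Conversely, an element of $\ker L\cap C^{2,\gamma}_{\gamma-2}$ is the sum of a $\Gamma$-invariant affine tensor and a decaying one. Subtracting an element of $J_0\mathcal Y$ and then an element of $K_0$ leaves an element of $K$.
\end{proof}

\subsection{Definition and properties of the reduced energy}
Fix $R_0$ so large that restriction to $B_{R_0}$ is injective on $K_1$, and that for small $\xi$,
\begin{equation}\label{J-lower}
\|J_\xi Y\|_{C^0(B_R)}\geq c|Y|R\qquad\text{for all }R\geq R_0 .
\end{equation}
Let $P$ be the $L^2(B_{R_0})$ projection onto $K_1$. By the inverse function theorem, if $h$ is small in $C^0(B_{R_0})$, there is a unique small pair $(\xi,Y)=(\xi(h),Y(h))$ such that
\[
P(h-h_\xi-J_\xi Y)=0 .
\]
This pair is a smooth function of $Ph$, and $d\xi_0(e)=e$ for $e\in K$.

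\begin{defn}
The \emph{reduced energy} of $h$ is $\cE(h):=F(\xi(h))$.
\end{defn}

It depends only on $h|_{B_{R_0}}$, and it is nonpositive if $g_b$ is stable. The point of the next result is that the weight $\gamma$ may be arbitrarily small.

\begin{prop}\label{prop-ell}
Let $\gamma\in(0,1)$. There is $C>0$ such that the following holds for all small $\eps$. Let $\|h\|_{C^{2,\gamma}_0}\leq\eps$, $g=g_b+h$ and $\Lambda:=\|\Phi(h)\|_{C^{0,\gamma}_\gamma}$. Then
\begin{equation}\label{ell1}
\|\Ric(g)\|_{C^0}+\|\rho^{-1}W(g)\|_{C^0}\leq C\Lambda,\qquad|\cE(h)|^{2-\theta}\leq C\Lambda^2,
\end{equation}
and for every $v\in C^0_\gamma$,
\begin{equation}\label{ell2}
\big|d\cE_h(v)-\tfrac12\langle\Pi\Phi(h),\Pi v\rangle\big|\leq C\Lambda\big(\eps|\Pi v|+\|v-\Pi v\|_{C^0(B_{R_0})}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $(\xi,Y)$ be the pair attached to $h$, so that $|\xi|+|Y|\leq C\eps$. Write
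\[
w:=h-h_\xi=J_\xi Y+k,\qquad Pk=0 .
\]
Let $\|k\|$ be the $C^{2,\gamma}_{\gamma-2}$ norm of $k$, which is finite. For $R\geq R_0$, let $|w|_R$ be the $C^{2,\gamma}_0$ norm of $w$ on $B_R$. We first show that
\begin{equation}\label{interp}
|w|_R^2\leq C\eps\|k\|R^{2-\gamma}.
\end{equation}
Using \eqref{J-lower}, we have for all $R\geq R_0$,
\[
|w|_R\leq C\eps,\qquad|w|_R\leq C|Y|R+C\|k\|R^{2-\gamma},\qquad|Y|R\leq C\eps+C\|k\|R^{2-\gamma}.
\]
If $k=0$, these force $Y=0$ and $w=0$. Otherwise define $R_*$ by $\|k\|R_*^{2-\gamma}=\eps$. For $R\geq R_*$, the first inequality gives \eqref{interp}. For $R\leq R_*$, the third inequality at radius $R_*$ gives $|Y|\leq C\eps/R_*$. The second then gives $|w|_R\leq C\eps R/R_*$. Hence $|w|^2_R\leq C\eps^2(R/R_*)^{2-\gamma}$, which is \eqref{interp}.

Now expand $\Phi$ at $h_\xi$:
\[
\Phi(h)=\zeta_\xi+Lk+(D\Phi_{h_\xi}-L)k+D\Phi_{h_\xi}(J_\xi Y)+\mathcal Q .
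\]
By \eqref{Phi}, the remainder satisfies $\|\mathcal Q\|_{C^{0,\gamma}_\gamma}\leq C\sup_{R\geq R_0}R^{\gamma-2}|w|_R^2\leq C\eps\|k\|$. The term $(D\Phi_{h_\xi}-L)k$ obeys the same bound. Together with \eqref{J-est}, this gives
\begin{equation}\label{expansion}
\|\Phi(h)-\zeta_\xi-Lk\|_{C^{0,\gamma}_\gamma}\leq C\eps(|\zeta_\xi|+\|k\|).
\end{equation}
The operator $L:C^{2,\gamma}_{\gamma-2}\to C^{0,\gamma}_\gamma$ is Fredholm with kernel $K_1$, and $Pk=0$. Hence $\|k\|\leq C\|Lk\|_{C^{0,\gamma}_\gamma}$. By \eqref{green}, $\zeta_\xi=\Pi(\zeta_\xi+Lk)$. Thus $|\zeta_\xi|+\|k\|\leq C\|\zeta_\xi+Lk\|_{C^{0,\gamma}_\gamma}$, and for small $\eps$ we deduce from \eqref{expansion} that
\begin{equation}\label{almost-orth}
|\zeta_\xi|+\|k\|\leq C\Lambda,\qquad|\Pi\Phi(h)-\zeta_\xi|\leq C\eps\Lambda .
\end{equation}

Expand $W$ in the same way. By \eqref{J-est}, $W(g)=W_\xi+DW_{g_\xi}(k)+\mathcal Q'$, and $\|\mathcal Q'\|_{C^1_{\gamma-1}}\leq C\eps\|k\|$ by \eqref{interp}. So $\|W(g)\|_{C^1_{\gamma-1}}\leq C\Lambda$. As $2\Ric(g)=\Li_{W(g)}g-\Phi(h)$, the first part of \eqref{ell1} follows. The second part follows from \eqref{F-est} and \eqref{almost-orth}. Finally,
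\[
|d\xi_h(v)-\Pi v|\leq C\eps|\Pi v|+C\|v-\Pi v\|_{C^0(B_{R_0})},
\]
and \eqref{ell2} follows again from \eqref{F-est} and \eqref{almost-orth}.
\end{proof}

\section{Stability of local maxima of $\lam$}\label{sec-4}

\subsection{An a priori estimate on the speed}
The following estimate is the main step for all our theorems. Its first assertion requires no form of stability.

\begin{prop}[Finite length]\label{prop-main}
Assume that $g_b$ is not Euclidean. Let $\tau\in(0,n-2)$ and $0<\kappa<\kappa(\tau)$. There are $\eps,C>0$ such that every Ricci-DeTurck flow on $[0,T]$, $1\leq T<\infty$, with
\begin{equation}\label{hyp}
|h|\leq\eps\big(\rho^{-\tau}+(1+t)^{-\tau/2}\big)
\end{equation}
satisfies
\begin{equation}\label{main-L2}
\int_1^T\nu(t)^{1+2\kappa}\,\cD(t)^2\,dt\leq C,\qquad\nu(t):=\min\{t,T+1-t\}.
\end{equation}
If $g_b$ is stable, then \eqref{main-L2} also holds with $\nu(t):=t$.
\end{prop}

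By the Cauchy-Schwarz inequality, \eqref{main-L2} implies
\begin{equation}\label{main-L1}
\int_{t_1}^{t_2}\cD\,dt\leq Ct_1^{-\kappa}+C(T+1-t_2)^{-\kappa},\qquad1\leq t_1\leq t_2\leq T,
\end{equation}
and the last term can be omitted if $g_b$ is stable.

\begin{proof}
Inequality \eqref{loj} persists when $\theta$ is decreased, so we may assume that $\theta<1$ and $2\kappa<\frac\theta{1-\theta}$. Fix $\gamma\in(0,\frac12)$ so small that
\[
q:=1+\tfrac\tau2-\gamma>1+\kappa .
\]
We treat both choices of $\nu$ together. Each is $1$-Lipschitz and satisfies $1\leq\nu\leq t$, and $\int_1^T\nu^{-a}dt\leq C_a$ for $a>1$. For functions of time, set $\|\phi\|^2_\nu:=\int_1^T\nu^{1+2\kappa}\phi^2dt$. Then $\|t^{-q}\|_\nu\leq C$ and $\|\phi\|_{L^1}\leq C\|\phi\|_\nu$. Below, $C$ is independent of $T$, of $\eps$, and of a parameter $\eta$ to be chosen at the end.

By \eqref{hyp} and (b),
\begin{equation}\label{interior}
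|\nabla^j\partial_t^ih|\leq C_{ij}\,\eps\min\{\rho,\sqrt t\}^{-\tau-j-2i},\qquad t\geq1 .
\end{equation}
Let $\chi_t:=\chi(\rho/\sqrt t)$, where $\chi$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
v:=\chi_t\,\partial_th,\qquad m(t):=\|v(t)\|_{C^0_{2\gamma}},\qquad M(t):=m(t-1)+t^{-q},
\]
with $m(t):=0$ for $t<1$. By \eqref{interior}, $m$ and $\cD$ are bounded by $C$ on $[1,T]$. Also $\|M\|_\nu\leq C(1+\|m\|_\nu)$.

Differentiating \eqref{Phi} in time gives
\begin{equation}\label{v-eq}
\partial_tv=Lv+\cR v+f,\qquad\|\mathbf a\|_{C^2_\tau}+\|\mathbf b\|_{C^1_{\tau+1}}+\|\mathbf c\|_{C^0_{\tau+2}}\leq C\eps,
\end{equation}
where the coefficients have been cut off outside the support of $v$. The error $f$ is supported in $\{\sqrt t\leq\rho\leq2\sqrt t\}$, and $|f|\leq Ct^{-2-\tau/2}$. In particular $\|f\|_{C^0_{2\gamma}}\leq Ct^{-q}$.

\begin{claim}\label{claim1}
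There is $R\geq R_0$, independent of $T$ and $\eps$, such that $z(t):=\|v-\Pi v\|_{C^0(B_R)}$ satisfies
\[
\|m\|_\nu\leq C\big(1+\|\Pi v\|_\nu+\|z\|_\nu\big).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
Let $m_0(t):=\|v(t)\|_{C^0}$. Apply Lemma \ref{lem-comp} to \eqref{v-eq}, starting at time $1$, with $\ell=\tau+2$ and with $2\Rm$ included in $\mathbf c$. Multiplying the result by $\rho^{2\gamma}$ gives
\[
m(t)\leq Ct^{-q}+C\int_1^t(1+t-s)^{-q}m_0(s)\,ds .
\]
We have $\nu(t)^{\frac12+\kappa}\leq C\nu(s)^{\frac12+\kappa}+C(1+t-s)^{\frac12+\kappa}$. Moreover $(1+t)^{-q}\in L^1(0,\infty)$ and $(1+t)^{\frac12+\kappa-q}\in L^2(0,\infty)$. Young's convolution inequality therefore yields
\[
\|m\|_\nu\leq C+C\|m_0\|_\nu+C\|m_0\|_{L^1}\leq C+C\|m_0\|_\nu .
\]
Finally $m_0\leq C|\Pi v|+z+R^{-2\gamma}m$, and the last term is absorbed if $R$ is large.
\end{proof}

\begin{claim}\label{claim2}
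For every $\eta\in(0,1)$, if $\eps$ is small enough, then $\|z\|_\nu\leq C\eta\|m\|_\nu+C_\eta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim2}]
We have $z\leq z^-+C|\Pi^+v|$, where $z^-:=\|\Pi^-v\|_{C^0(B_R)}$. Lemma \ref{lem-loc}, with weight $2\gamma$, gives $S$ such that
\[
z^-(t)\leq\eta\,m(t-S)+C_\eta t^{-q},\qquad2S\leq t\leq T .
\]
For these $t$ we have $\nu(t-S)\geq S$, hence $\nu(t)\leq2\nu(t-S)$. As $z^-$ is bounded on $[1,2S]$, we get $\|z^-\|_\nu\leq C\eta\|m\|_\nu+C_\eta$.

If $g_b$ is stable, then $\Pi^+=0$ and we are done. Otherwise $\nu(t)\leq T+1-t$. Let $e\in K^+$ satisfy $Le=\mu e$ with $\mu>0$. Integrating by parts in \eqref{v-eq} gives $\frac d{dt}\langle v,e\rangle=\mu\langle v,e\rangle+O(\eps m+t^{-q})$. We solve this equation backwards from $T$:
\[
|\langle v(t),e\rangle|\leq Ce^{-\mu(T-t)}+C\int_t^Te^{-\mu(s-t)}\big(\eps m(s)+s^{-q}\big)ds .
\]
Since $\nu(t)\leq(1+s-t)\nu(s)$ for $s\geq t$, Young's inequality gives $\|\Pi^+v\|_\nu\leq C+C\eps\|m\|_\nu$. It suffices to take $\eps\leq\eta$.
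\end{proof}

\begin{claim}\label{claim3}
Let $t_*:=\max\{2,R_0^2\}$. Then $\cD\leq CM$ for $t\geq t_*$. Moreover, with $a:=\frac2{2-\theta}\in(1,2)$,
\[
\|\Pi v\|^2_\nu\leq C+C\|M\|_\nu^a+C\|M\|_\nu\big(1+\eps\|M\|_\nu+\|z\|_\nu\big).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim3}]
We may assume $T\geq t_*$. Let $t\geq t_*$. By \eqref{growth} and interior $W^{2,p}$ estimates at unit scale, $|v|+|\nabla v|\leq CM\rho^{-2\gamma}$. Using the gradient bound for points at distance at most $1$, and the bound on $|v|$ otherwise, we get $\|v\|_{C^{0,\gamma}_\gamma}\leq CM$.

Let $\tilde h:=\chi_th$. The tensor $\Phi(\tilde h)-v$ is supported in $\{\sqrt t\leq\rho\leq2\sqrt t\}$, and \eqref{interior} gives
\[
\|\tilde h\|_{C^3_0}\leq C\eps,\qquad\|\Phi(\tilde h)-v\|_{C^1_\gamma}\leq Ct^{-q}.
\]
So Proposition \ref{prop-ell} applies to $\tilde h$, with $\Lambda\leq CM$. By \eqref{ell1}, the three quantities in $\cD$ are bounded by $CM$ on $\{\rho\leq\sqrt t\}$. Elsewhere they are bounded by $Ct^{-1-\tau/2}$, by \eqref{interior}. Hence $\cD\leq CM$.

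Let $E(t):=\cE(h(t))$. On $B_{R_0}$ we have $\tilde h=h$ and $v=\partial_th$. Thus \eqref{ell1} and \eqref{ell2} give
\[
|E|\leq CM^a,\qquad E'\geq\tfrac12|\Pi v|^2-CM\big(\eps M+z+t^{-q}\big).
\]
Multiply the second inequality by $\nu^{1+2\kappa}$ and integrate by parts on $[t_*,T]$. The boundary term at $t_*$ is bounded. The boundary term $\nu(T)^{1+2\kappa}E(T)$ is bounded from above: either $\nu(T)=1$, or $g_b$ is stable and $E\leq0$. The remaining term is controlled by H\"older's inequality:
\[
\int_{t_*}^T\nu^{2\kappa}|E|\,dt\leq C\|M\|_\nu^a\Big(\int_1^T\nu^{2\kappa-\frac1{1-\theta}}dt\Big)^{1-\frac a2}\leq C\|M\|^a_\nu,
\]
because $2\kappa-\frac1{1-\theta}<-1$. This proves the claim.
\end{proof}

Let $Z:=\|m\|_\nu$, which is finite. For $\eps\leq\eta$ small enough, the three claims give
\[
Z^2\leq C\eta Z^2+C_\eta(1+Z+Z^a).
\]
Fix $\eta$ with $C\eta\leq\frac12$, and then fix $\eps$. Since $a<2$, $Z$ is bounded independently of $T$. As $\cD$ is bounded and $\cD\leq CM$ for $t\geq t_*$, estimate \eqref{main-L2} follows.
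\end{proof}

\subsection{Weighted estimates for the Ricci flow}
We now remove the gauge.

\begin{prop}[A priori $C^{2,\alpha}_\tau$ estimate]\label{prop-holder}
Let $\tau\in(0,n-2)$ and $\alpha\in(0,1)$. Let $h$ be a Ricci-DeTurck flow on $[0,T]$ with smooth initial data, and assume that
\[
\omega:=\|h_0\|_{C^{2,\alpha}_\tau}+\int_0^T\cD\,dt
\]
is small enough. Then the associated Ricci flow satisfies $\|\bar g(t)-g_b\|_{C^{2,\alpha}_\tau}\leq C\omega$, with $C$ independent of $T$. On $\RR^n$, the same holds with $\omega:=\|h_0\|_{C^{2,\alpha}_\tau}$.
\end{prop}

\begin{proof}
By \eqref{ext2}, $\|h(t)\|_{C^0_\tau}\leq C\omega$, so (c) applies. Fix $x\in N$. Let $r:=\rho(x)$ and $U:=B(x,cr)$, and set
\[
I_j(t):=r^j\sup_U|\nabla^{\bar g,j}\Ric(\bar g(t))|_{\bar g}=r^j\sup_{\psi_t(U)}|\nabla^{g,j}\Ric(g(t))|_g .
\]
We first prove that for all $\delta\in(0,1]$,
\begin{equation}\label{I-est}
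\int_0^T(I_0+I_1+I_2)\,dt\leq C\omega r^{-\tau},\qquad\int_0^T\min\{I_2,\delta I_3\}\,dt\leq C\omega r^{-\tau}\delta^\alpha .
\end{equation}

Consider the times $t\leq r^2$. Since $|W|\leq C\omega/\rho$, the function $\rho$ is comparable to $r$ on $\psi_t(U)$. By (c), $I_0\leq C\omega r^{-\tau-2}$, and $I_j\leq C\omega r^{-\tau-2}(t/r^2)^{(\alpha-j)/2}$ for $j=1,2,3$. So these times contribute as required; in the second integral, split at $t=\delta^2r^2$.

Consider the times $t\geq r^2$. On $\RR^n$, \eqref{ext2} and (b) give $I_j\leq C\omega t^{-1-\tau/2}$, which suffices. In the other cases, $|\partial_t\log(\rho\circ\psi_t)|\leq C\cD$, so $\rho$ stays comparable to $r$ on $\psi_t(U)$. The Ricci tensor of $g(t)$ solves $\partial_t\Ric=\Delta_{L,g}\Ric+\Li_W\Ric$, where $\Delta_{L,g}$ is the Lichnerowicz operator of $g$. By (c), Lemma \ref{lem-comp} applies to this system with $\ell=\tau+2$. It gives $|\Ric(g(t))|\leq C\Theta(\rho,t)$, where
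\[
\Theta(r,t):=\omega(r^2+t)^{-1-\frac\tau2}+\int_0^t(r^2+t-s)^{-1-\frac\tau2}\cD(s)\,ds .
\]
Note that $\Theta(r',t')\leq C\Theta(r,t)$ when $r'$ is comparable to $r$ and $t-r^2\leq t'\leq t$. Interior estimates for the same linear system at scale $r$ thus give $I_j(t)\leq C\Theta(r,t)$ for $j\leq3$. By Fubini's theorem, $\int_0^T\Theta(r,t)\,dt\leq C\omega r^{-\tau}$. This proves \eqref{I-est}.

The bound on $\int I_0$ shows that $|\bar g(t)-g_b|\leq C\omega r^{-\tau}$ on $U$. The tensor $\cC:=\cC(\bar g(t))$ satisfies
\[
\partial_t\cC=\bar g^{-1}\ast\nabla^{\bar g}\Ric(\bar g),\qquad\partial_t\nabla\cC=\bar g^{-1}\ast\big(\nabla^{\bar g,2}\Ric(\bar g)+\cC\ast\nabla^{\bar g}\Ric(\bar g)\big).
\]
Integrating with \eqref{I-est} gives $r|\cC|+r^2|\nabla\cC|\leq C\omega r^{-\tau}$. The oscillation of $\partial_t\nabla\cC$ between two points of $U$ at distance $\delta r$ is then at most
\[
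Cr^{-2}\big(\min\{I_2,\delta I_3\}+\delta I_1+\delta I_2\big).
\]
Integrating once more gives $r^{2+\alpha}[\nabla\cC]_\alpha\leq C\omega r^{-\tau}$. Since $\nabla\bar g=\bar g\ast\cC$, the proposition follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-A} and \ref{thm-B}}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Choose $\tau'\in(2\kappa,\tau)$, so that $\kappa<\kappa(\tau')$. On $\RR^n$, \eqref{ext1} and (b) give global existence and $\|\nabla^jh(t)\|_{C^0}\leq C_j\delta t^{-(\tau'+j)/2}$ for $t\geq1$, and the theorem follows. So assume that $g_b$ is not Euclidean.

We may take $\eps$ small and $\delta\leq\eps$. Let $[0,T]$ be any interval on which $\|h\|_{C^0}\leq\eps$. By \eqref{ext1}, Proposition \ref{prop-main} applies on it, with $\tau'$ in place of $\tau$. By (a) and \eqref{main-L1}, for every $t_0\geq1$,
\[
\sup_{[0,T]}\|h\|_{C^0}\leq e^{Ct_0}\delta+Ct_0^{-\kappa}.
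\]
Choose $t_0$, and then $\delta$, so that the right-hand side is at most $\eps/2$. By continuity, the flow exists for all time and $\|h\|_{C^0}\leq\eps/2$. Letting $T\to\infty$ in \eqref{main-L1}, we obtain
\begin{equation}\label{tail}
\int_t^\infty\cD\,ds\leq Ct^{-\kappa},\qquad t\geq1,
\end{equation}
with $C$ independent of $\delta$. So $h(t)$ converges uniformly at the stated rate. By \eqref{interior} and interpolation, it converges in every $C^k$, and the limit metric is ALE of order $\tau'$. The limit is Ricci-flat by \eqref{tail}. The $L^p$ bound is the last estimate of Lemma \ref{lem-ext}, with $\tau=n/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Since $C^{2,\alpha}_\tau\subset\mathcal M_\tau$, the Ricci-DeTurck flow with the same initial metric is immortal. If $g_b$ is not Euclidean, we use (a), \eqref{ext2} and (c) on $[0,t_0]$, and \eqref{tail} afterwards. For each $t_0\geq1$ and all small $\delta$, this gives
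\begin{equation}\label{total}
\int_0^\infty\cD\,dt\leq Ct_0e^{Ct_0}\delta+Ct_0^{-\kappa}.
\end{equation}
Hence the quantity $\omega$ of Proposition \ref{prop-holder} tends to $0$ with $\delta$. On $\RR^n$ this is true by definition. In both cases the Ricci flow stays in $B_{C^{2,\alpha}_\tau}(g_b,\eps)$ if $\delta$ is small.

The metrics $\bar g(t)$ and $g(t)$ are isometric, so $\int_t^\infty\|\partial_s\bar g\|_{C^0}ds\leq Ct^{-\kappa}$ by Theorem \ref{thm-B}. This gives the convergence in $C^0$, and interpolation gives the convergence in $C^{2,\alpha'}_{\tau'}$. The limit is Ricci-flat, with Euclidean volume growth and curvature $O(\rho^{-2-\tau})$. It is therefore ALE by \cite{BKN}.
\end{proof}

\begin{rk}\label{rk-flat}
In the Euclidean case these two proofs do not use the stability of $g_b$.
\end{rk}

\subsection{A discussion on optimality}

\begin{prop}\label{prop-sharp}
Let $(N^n,g_b)$, $n\geq4$, be any Ricci-flat ALE manifold. Let $\tau\in[0,n-2)$, and let $\eps>0$ be small. There is a smooth tensor $k\in C^3_\tau$ such that, for all small $\delta>0$, the Ricci flow $\bar g(t)$ starting at $g_b+\delta k$ behaves as follows.
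\begin{enumerate}
\item If $\tau=0$, it does not remain in $B_{C^{2,\alpha}_0}(g_b,\eps)$ for all $t\in[0,\infty)$.
\item If $\tau>0$, and it remains in this ball and converges uniformly to $\bar g_\infty$, then $\|\bar g(t)-\bar g_\infty\|_{C^0}\geq c\,\delta\,t^{-\tau/2}$ for $t\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
We look for $k$ whose linearized scalar curvature satisfies $D\R(k)\geq c\rho^{-2-\tau}$. For $0<s<n-2$, and $D_0$ close enough to $4$ in \eqref{sigma},
\[
D\R(\sigma^{-s/2}g_b)=-(n-1)\Delta\sigma^{-s/2}\geq c\rho^{-2-s}.
\]
If $\tau>0$, take $k:=\sigma^{-\tau/2}g_b$. If $\tau=0$, the scalar curvature of a cone gives
\[
D\R(\chi_\infty\,d\rho\otimes d\rho)=(n-1)(n-2)\rho^{-2}+O(\rho^{-n-1}),
\]
so we take $k:=\chi_\infty\,d\rho\otimes d\rho+\Lambda\sigma^{-1/2}g_b$ with $\Lambda$ large. In both cases $\R_{\bar g(0)}\geq c\delta\rho^{-2-\tau}$ for small $\delta$.

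Suppose that the flow remains in the ball for all time. Then $\Delta_{\bar g(t)}\rho^2\leq C_1$ for some constant $C_1$, so $(\rho^2+C_1t)^{-1-\tau/2}$ is a subsolution of the heat equation along the flow. The scalar curvature is a supersolution. Hence
\[
-\partial_t\log d\mu_{\bar g(t)}=\R_{\bar g(t)}\geq c\delta(\rho^2+C_1t)^{-1-\tau/2}.
\]
Integrate over $[t,\infty)$ at a fixed point. If $\tau=0$, the volume form tends to $0$, which is a contradiction. If $\tau>0$, we obtain (2).
\end{proof}

\begin{rk}
Part (1) concerns the Ricci flow itself, as does Theorem \ref{thm-A}. It does not decide whether non-decaying perturbations stay close to $g_b$ modulo diffeomorphisms. This is true on $\RR^n$ by \cite{KL}, and we leave it open in the other cases.
\end{rk}

\section{Instability and ancient Ricci flows}\label{sec-5}

\begin{proof}[Proof of Theorem \ref{thm-C}]
Fix $\tau'\in(\frac{n-2}2,\tau)$ and $\alpha'\in(0,\alpha)$. There are metrics $g_i$ with $\lam(g_i)>0$ and $\delta_i:=\|g_i-g_b\|_{C^{2,\alpha}_\tau}\to0$. By mollification and the continuity of $\lam$ in $C^{2,\alpha'}_{\tau'}$, we may take them smooth.

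The Ricci flow starting at $g_i$ cannot stay in a small $C^{2,\alpha}_\tau$-ball and converge in $C^{2,\alpha'}_{\tau'}$ to a Ricci-flat metric. Indeed, $\lam$ would be nondecreasing along it and would tend to $0$. By Remark \ref{rk-flat}, $g_b$ is therefore not Euclidean.

Fix a small $\eps>0$. Let $h_i$ be the Ricci-DeTurck flow starting at $g_i-g_b$, and let $T_i$ be the first time at which $\|h_i\|_{C^0}=\eps$. By (a), $T_i\to\infty$. By \eqref{ext2}, $|h_i|\leq C\eps\rho^{-\tau}$ up to time $T_i$, so Proposition \ref{prop-main} applies. If $T_i=\infty$, letting $T\to\infty$ in \eqref{main-L1} gives \eqref{tail} and \eqref{total}. For large $i$, the proof of Theorem \ref{thm-A} would then produce the convergence that we have just excluded. So $T_i<\infty$ for large $i$.

For $t\leq0$, $t_0\geq1$ and large $i$, (a) and \eqref{main-L1} give
\[
\sup_{[0,T_i+t]}\|h_i\|_{C^0}\leq e^{Ct_0}\delta_i+Ct_0^{-\kappa}+C(1+|t|)^{-\kappa}.
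\]
By \eqref{ext2}, the same bound holds in $C^0_\tau$, up to a constant factor. By (b), a subsequence of $h_i(T_i+\cdot)$ converges locally smoothly to a Ricci-DeTurck flow $h$ on $N\times(-\infty,0]$. Letting $i\to\infty$ and then $t_0\to\infty$, and using Fatou's lemma in \eqref{main-L2}, we find that this flow satisfies
\begin{equation}\label{ancient}
\|h(t)\|_{C^j_\tau}\leq C_j\min\{\eps,(1+|t|)^{-\kappa}\},\qquad\int_{-\infty}^0(1+|t|)^{1+2\kappa}\cD^2\,dt\leq C .
\end{equation}
The uniform decay $|h_i|\leq C\eps\rho^{-\tau}$ also shows that $\|h(0)\|_{C^0}=\eps$. Let $g(t):=g_b+h(t)$.

\begin{claim}\label{claim4}
The metrics $g(t)$ are not all Ricci-flat.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim4}]
Otherwise $\partial_tg=\Li_Wg$, and \eqref{DW} gives $\partial_tW=\Delta_gW-(\Li_Wg)^{ij}\cC(g)_{ij}$. By \eqref{ancient}, Lemma \ref{lem-comp} applies to this system with $\ell=\tau+1>2$ and $\mu=C\eps$. Letting the initial time tend to $-\infty$, we get $\sup|W|\leq C\eps\sup|W|$. As $\eps$ is small, $W=0$. Then $h$ is constant in time, so it vanishes by \eqref{ancient}. This contradicts $\|h(0)\|_{C^0}=\eps$.
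\end{proof}

It remains to remove the gauge. Let $\psi_{s,t}$ be the flow of $-W$ from time $s$ to time $t$. By \eqref{ancient} and H\"older's inequality, $\cD^{1-\eta}$ is integrable on $(-\infty,0]$ for all small $\eta\geq0$. In particular, $\rho\circ\psi_{s,t}$ is uniformly comparable to $\rho$. All derivatives of $W$ are bounded, so interpolation gives $\int_{-\infty}^0\|W\|_{C^j(B_R)}dt<\infty$ for all $j$ and $R$. Hence $\psi_{s,t}$ and its inverse converge locally smoothly as $s\to-\infty$, and the limit $\psi_t$ is a diffeomorphism.

The family $\bar g(t):=\psi_t^*g(t)$ is an ancient Ricci flow, and it is not Ricci-flat by Claim \ref{claim4}. For large $|t|$, Proposition \ref{prop-holder} on $[s,t]$ and \eqref{ancient} give
\[
\|\psi_{s,t}^*g(t)-g_b\|_{C^{2,\alpha}_\tau}\leq C|t|^{-\kappa}.
\]
Letting $s\to-\infty$ ends the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
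Theorem \ref{thm-A} shows that (1) implies (2). If (2) holds, an ancient flow converging to $g_b$ in $C^{2,\alpha}_\tau$ stays in every ball centered at $g_b$, so (3) holds. If (1) fails, apply Theorem \ref{thm-C} with a weight $\tau_1\in(\frac{n-2}2,n-2)$ such that $\tau_1\geq\tau$. The resulting flow contradicts (3).
\end{proof}

\end{document}
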